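\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cst}{\mathrm{C}^*}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\Prob}{Prob}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[ONL and the Akemann--Ostrand property]{Operator norm localization for convolution operators and the Akemann--Ostrand property}
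\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every bi-exact group has the Akemann--Ostrand property (AO). We show that the converse fails in both possible ways: there is a finitely generated exact group with (AO) which is not bi-exact, and there are finitely generated groups with (AO) which are not exact. The first group is the double of a free group along a malnormal subgroup. We characterize (AO) for such doubles by a weak form of the operator norm localization property of the Schreier graph, and we show that this weak form does not imply property A.
\end{abstract}
\maketitle

\section{Introduction}

Given a countable group $\Gamma$, its left and right regular representations commute, and so they define a $*$-homomorphism
\begin{equation}\label{EqAO}
\cst_\lambda(\Gamma)\odot\cst_\rho(\Gamma)\to \cB(\ell_2(\Gamma))/\cK(\ell_2(\Gamma)).
\end{equation}
Akemann and Ostrand discovered that for free groups this map is continuous for the minimal tensor norm (\cite{AO}). This phenomenon underlies Skandalis's examples of $\cst$-algebras which are not $K$-nuclear (\cite{Ska}) and Ozawa's solidity theorem (\cite{OzSolid}). It is usually verified through a form of amenability at infinity. There are thus two conditions to compare:
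\begin{enumerate}
\item[(I)] $\Gamma$ is \emph{bi-exact}: it is exact, and there is $\mu\colon\Gamma\to\Prob(\Gamma)$ such that
\begin{equation}\label{EqBiexact}
\lim_{x\to\infty}\|\mu(sxt)-s\mu(x)\|_1=0\quad\text{for all }s,t\in\Gamma.
\end{equation}
\item[(II)] $\Gamma$ has the \emph{Akemann--Ostrand property} (AO): the map \eqref{EqAO} is continuous for the minimal tensor norm.
\end{enumerate}
An exact group satisfies (I) if and only if it satisfies (II) and the resulting map on the minimal tensor product has a unital completely positive lift (\cite[Lemma 15.1.4]{BO}). See \cite{AD,DP} for more on these conditions. The problem of whether (II) implies (I) has two halves: must a group with (AO) be exact, and must an exact group with (AO) be bi-exact? As far as we know, both have remained open. We answer both in the negative.

Our first result resembles those of Braga, Farah, and Vignati (\cite{BFV}). The operator norm localization property (ONL) of a metric space asks that operators of bounded propagation almost attain their norms on vectors whose supports have bounded diameter. For uniformly locally finite spaces it is equivalent to property A (\cite{Sako}). In \cite{BFV}, localization is required only of a restricted class of operators, namely certain projections, and this is shown to amount to the absence of noncompact ghosts of a matching kind. Here a \emph{ghost} is an operator whose matrix entries vanish at infinity. We state an analogous equivalence for another class of operators.

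Let $F$ be a nonabelian free group of finite rank and let $A$ be a proper \emph{malnormal} subgroup, so $A\cap gAg^{-1}=\{1\}$ for all $g\in F\setminus A$. Give $X=F/A$ the metric of the Schreier graph and let $\pi_X$ be the representation of $F$ on $\ell_2(X)$. Let $U_n$ be the complement of the ball of radius $n$ about the coset $A$. We write $\chi_U$ for the projection onto $\ell_2(U)$.

\begin{definition}
The space $X$ has \emph{ONL for convolution operators} if for all $f\in\C F$ and $\eps>0$ there is $s>0$ such that, for every $n$, some unit vector $\xi\in\ell_2(X)$ satisfies
\[
\diam(\supp\xi)\leq s\quad\text{and}\quad\|\pi_X(f)\chi_{U_n}\xi\|\geq(1-\eps)\|\pi_X(f)\chi_{U_n}\|.
\]
\end{definition}

Below, $\|\cdot\|_e$ is the essential norm and $\|\cdot\|_r$ is the norm of the reduced group $\cst$-algebra. The next two results are proved in \S\ref{SecONL}.

\begin{theorem}\label{ThmChar}
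For $F$, $A$, and $X$ as above, the following are equivalent:
\begin{enumerate}
\item\label{Char1} $X$ has ONL for convolution operators.
\item\label{Char2} Every ghost in $\cst(\pi_X(F))$ is compact.
\item\label{Char3} $\|\pi_X(f)\|_e\leq\|f\|_r$ for all $f\in\C F$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{ThmExample}
There are $F$ and $A$ as above such that $X$ has ONL for convolution operators and contains a disjoint sequence of isometrically embedded finite cubic graphs whose girths tend to infinity.
\end{theorem}

A space containing such a sequence does not have property A (\cite{Wil}). Hence the restricted form of ONL is strictly weaker than the usual one.

\subsection{Application to bi-exactness}
The restricted form of ONL is exactly what (AO) requires of the double $F*_AF$.

\begin{theorem}\label{ThmDouble}
For $F$, $A$, and $X$ as above, $F*_AF$ has (AO) if and only if $X$ has ONL for convolution operators.
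\end{theorem}

Bi-exactness, on the other hand, is obstructed by the cubic graphs of Theorem \ref{ThmExample}. This gives our main result.

\begin{theorem}\label{ThmMain}
There is a finitely generated, torsion-free, exact group which has (AO) and is not bi-exact. It can be taken to be an extension of a free group by a free group.
\end{theorem}

\begin{corollary}\label{CorMain}
For the group $\Gamma$ constructed in Theorem \ref{ThmMain}, the extension of \eqref{EqAO} to the minimal tensor product has no unital completely positive lift, and $L(\Gamma)$ is a solid $\mathrm{II}_1$ factor which is not biexact in the sense of \cite{DP}.
\end{corollary}

\subsection{Application to exactness}
For the other half of the problem we localize near relators, rather than on bounded sets. The terminology is explained in \S\ref{SubLabel}.

\begin{theorem}\label{ThmSC}
The group defined by a $\frac1{100}$-small labelling of a sequence of finite graphs has (AO). In particular, there are finitely generated non-exact groups with (AO).
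\end{theorem}

\subsection{A word on earlier work}
Ding and Peterson gave examples of solid von Neumann algebras which are not biexact, coming from Gaussian actions and $q$-Gaussian algebras (\cite{DP}). Non-liftable maps from $\cst_\lambda(F)$ to the Calkin algebra were first obtained by Haagerup and Thorbj{\o}rnsen, using random matrices (\cite{HT}). The difference here is that the map is prescribed by the group. The closest result to Theorem \ref{ThmSC} is Oyakawa's theorem that finitely generated classical $C'(1/33)$ groups are bi-exact (\cite{Oya}). The non-exact groups to which Theorem \ref{ThmSC} applies are due to Osajda (\cite{Osa}). Zhao and Dong recently separated exactness from local reflexivity for reduced group $\cst$-algebras (\cite{ZD}). In contrast with Theorem \ref{ThmExample}, a norm condition on the whole Roe algebra does force property A: it suffices that the maximal and reduced norms agree (\cite{FLZ}; see also \cite{DT}). Borrowed techniques are credited where they are used.

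\section{Preliminaries}

\subsection{Actions which are tempered at infinity}
A unitary representation $u$ of a countable group $G$ is \emph{tempered} if $\|u(f)\|\leq\|f\|_r$ for all $f\in\C G$. Temperedness is preserved by subrepresentations, direct sums, and induction from subgroups (\cite[Appendix F]{BHV}). For a $G$-set $\Omega$, we denote the permutation representation on $\ell_2(\Omega)$ by $\pi_\Omega$. It is tempered if all stabilizers are finite.

\begin{definition}
An action of $G$ on a countable set $\Omega$ is \emph{tempered at infinity} if $\|\pi_\Omega(f)\|_e\leq\|f\|_r$ for all $f\in\C G$.
\end{definition}

The minimal tensor product of $\cst_\lambda(\Gamma)$ and $\cst_\rho(\Gamma)$ is the reduced $\cst$-algebra of $\Gamma\times\Gamma$. So $\Gamma$ has (AO) precisely when the action $(a,b)x=axb^{-1}$ of $\Gamma\times\Gamma$ on $\Gamma$ is tempered at infinity.

The following trick is standard in the theory of rapid decay and of strong convergence (see, e.g., \cite{LM}).

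\begin{lemma}\label{LemPower}
Let $G$ be a finitely generated group acting on $\Omega$. Suppose there is a polynomial $p$ such that $\|\pi_\Omega(f)\|_e\leq p(n)\|f\|_r$ whenever $n\geq1$ and $f$ is supported in the ball of radius $n$. Then the action is tempered at infinity.
\end{lemma}

\begin{proof}
For such $f$ we have $\|\pi_\Omega(f)\|_e^{2k}=\|\pi_\Omega((f^*f)^k)\|_e\leq p(2kn)\|f\|_r^{2k}$. Take $2k$-th roots and let $k\to\infty$.
\end{proof}

\subsection{Labelled graphs}\label{SubLabel}
A \emph{labelling} of a graph by a finite set $S$ gives each edge an orientation and a letter of $S$. A path $p$, going from $p_-$ to $p_+$, then reads a word $\lab(p)$ in $S\cup S^{-1}$. A path is \emph{reduced} if it does not backtrack, and a labelling is \emph{reduced} if reduced paths read reduced words. For a reduced labelling, two paths with the same label which are at the same vertex at some time are equal.

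Let $(Z_j)_j$ be finite connected graphs, each containing a cycle, and let $\lambda>0$. We call a labelling of $Z=\bigsqcup_jZ_j$ by a finite set \emph{$\lambda$-small} if it is reduced and, for each $j$, a reduced path in $Z_j$ of length at least $\lambda\girth(Z_j)$ shares its label with no other path in $Z$.

\begin{theorem}[{Osajda, \cite[Theorem 2.7]{Osa}}]\label{ThmOsajda}
Let $\lambda>0$, and let $(Z_j)_j$ be finite connected graphs of uniformly bounded degree such that $\girth(Z_j)\to\infty$ and $\sup_j\diam(Z_j)/\girth(Z_j)<\infty$. Then some subsequence has a $\lambda$-small labelling.
\end{theorem}

There are cubic graphs satisfying these hypotheses. Indeed, a cubic graph of least order among those of girth at least $g$ has diameter at most $g$ (\cite{ES}).

\section{ONL for convolution operators}\label{SecONL}

Let $S$ be a basis of $F$. Our convention is that the Schreier graph $X$ has an edge labelled $s\in S$ from $x$ to $s^{-1}x$. The path from $x$ which reads $w$ then ends at $w^{-1}x$.

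Malnormality of $A$ says that each $w\neq1$ fixes at most one point of $X$. Consequently $X$ is infinite and, for every $n$,
\begin{equation}\label{EqTree}
w\mapsto wx\ \text{ is injective on }\{|w|\leq n\}\text{ for all but finitely many }x.
\end{equation}

\begin{proof}[Proof of Theorem \ref{ThmChar}]
For finitely supported $c\in\ell_2(F)$ and $x\in X$, let $c^x=\sum_wc(w)\delta_{wx}$. Fix $f\in\C F$ and $s>0$. By \eqref{EqTree}, if $x$ lies outside a finite set depending on $f$ and $s$, then
\begin{equation}\label{EqTransplant}
\|c^x\|=\|c\|\quad\text{and}\quad\|\pi_X(f)c^x\|=\|f*c\|
\end{equation}
for all $c$ supported in the ball of radius $s$. Note also that $\|\pi_X(f)\chi_{U_n}\|$ decreases to $\|\pi_X(f)\|_e$.

\eqref{Char1}$\Rightarrow$\eqref{Char3}: Let $s$ be given by \eqref{Char1} for $f$ and $\eps$. If $n$ is large and $\xi$ is a unit vector with $\diam(\supp\xi)\leq s$, then \eqref{EqTransplant} gives $\|\pi_X(f)\chi_{U_n}\xi\|\leq\|f\|_r$. Hence $(1-\eps)\|\pi_X(f)\|_e\leq\|f\|_r$.

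\eqref{Char3}$\Rightarrow$\eqref{Char1}: Let $f\neq0$ and $\eps\in(0,1)$. Pick a finitely supported unit vector $c$ with $\|f*c\|>(1-\eps)\|f\|_r$. For all large $n$ we have $\|f*c\|\geq(1-\eps)\|\pi_X(f)\chi_{U_n}\|$, and we take $\xi=c^x$ with $x$ sufficiently far out. For each of the finitely many remaining $n$, some finitely supported vector will do.

\eqref{Char2}$\Leftrightarrow$\eqref{Char3}: By \eqref{EqTransplant}, $\|f\|_r\leq\|\pi_X(f)\|$. So there is a canonical quotient map $q\colon\cst(\pi_X(F))\to\cst_\lambda(F)$. By \eqref{EqTree} and density, every $a\in\cst(\pi_X(F))$ satisfies
\[
\lim_{x\to\infty}\langle a\delta_x,\delta_{wx}\rangle=\langle q(a)\delta_1,\delta_w\rangle\quad\text{for all }w\in F.
\]
If $a$ is a ghost, this gives $q(a)\delta_1=0$, and so $q(a)=0$. If $q(a)=0$, the formula for $a^*a$ gives $\|a\delta_x\|\to0$, and so $a$ is a ghost. Thus $\ker q$ is the set of ghosts in $\cst(\pi_X(F))$. Condition \eqref{Char3} says that the map to the Calkin algebra factors through $q$, that is, that $\ker q$ consists of compact operators.
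\end{proof}

For Theorem \ref{ThmExample}, we label the cubic graphs so that nearby paths never read the same word. A convolution operator then cannot put much weight on them. The labelling comes from the next lemma, a variant of the nonrepetitive colorings of \cite{AGHR} and \cite[\S2]{Osa}.

\begin{lemma}\label{LemColor}
Let $\cC$ be a countable graph of degree at most $4$. There is a coloring $\kappa$ of its vertices by finitely many colors with the following property. If $m\geq1$, and $p=(p_0,\dots,p_m)$ and $q=(q_0,\dots,q_m)$ are injective paths with $d(p_0,q_0)\leq2m$ and $p_t\neq q_t$ for all $t$, then $\kappa(p_t)\neq\kappa(q_t)$ for some $t$.
\end{lemma}

\begin{proof}
Color the vertices independently and uniformly with $5^{27}$ colors. For each pair $(p,q)$ as in the statement, consider the event that $\kappa(p_t)=\kappa(q_t)$ for all $t$. Each of the sets $\{p_t,q_t\}$ meets at most two of the others, so at least $m/3$ of them are pairwise disjoint. The event therefore has probability at most $5^{-9m}$. Give it the weight $5^{-8m}$.

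A vertex $v$ lies on at most $5^{7m}$ such pairs of length $m$. Indeed, $p_0$ is within distance $3m$ of $v$, $q_0$ is within distance $2m$ of $p_0$, and there are then at most $4^m$ choices for each path. So the events involving $v$ have total weight at most $\sum_{m\geq1}5^{-m}=1/4$. An event of length $m$ involves at most $4m$ vertices. Hence the product of $1-\mathrm{weight}$, over the events sharing a vertex with it, is at least $(3/4)^{4m}$. As
\[
5^{-9m}\leq5^{-8m}(3/4)^{4m},
\]
the Lov\'asz local lemma (\cite[Lemma 5.1.1]{AS}) shows that any finitely many of the events can be avoided. By compactness, all of them can be avoided.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmExample}]
By Theorem \ref{ThmOsajda}, there are finite connected cubic graphs $(Z_j)_j$, with girths tending to infinity, which have a $\frac16$-small labelling. Join each $Z_j$ to $Z_{j+1}$ by one edge, in such a way that the new edges are pairwise disjoint, and label these edges by one new letter. The resulting graph $\cC$ is connected, has degree at most $4$, and its labelling is reduced.

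Let $\kappa$ be given by Lemma \ref{LemColor}. Refine the labelling by replacing the letter $s$ on an edge from $y$ to $y'$ with $(s,\kappa(y),\kappa(y'))$. Let $S$ be the resulting finite alphabet and let $F$ be the free group on $S$. Attach labelled trees to $\cC$ so that every vertex has exactly one incoming and one outgoing edge with each label. This produces the Schreier graph $X$ of a proper subgroup $A$ of $F$. Every edge outside $\bigsqcup_jZ_j$ is a bridge, so each $Z_j$ is isometrically embedded.

\begin{claim}
The subgroup $A$ is malnormal.
\end{claim}

\begin{proof}
Suppose $w\neq1$ fixes $x$ and $x'$. After conjugating, we may assume that $w$ is cyclically reduced. The closed paths $p$ and $p'$ which read $w$ from $x$ and from $x'$ then lie in $\cC$. A shortest nontrivial closed subpath of $p$ is a cycle. So it lies in some $Z_j$ and has length at least $\girth(Z_j)$. The corresponding subpath of $p'$ has the same label, and in particular it uses none of the joining edges. By smallness the two subpaths are equal. Hence $p=p'$ and $x=x'$.
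\end{proof}

\begin{claim}\label{ClaimRD}
If $f\in\C F$ is supported in the ball of radius $n$, then $\|\pi_X(f)\|_e\leq(n+1)^3\|f\|_2$.
\end{claim}

\begin{proof}
Let $B$ be the finite set of exceptions in \eqref{EqTree}. Let $\xi,\eta\in\ell_2(X)$ be unit vectors, with $\xi$ vanishing on $B$. Then
\begin{equation}\label{EqPaths}
|\langle\pi_X(f)\eta,\xi\rangle|\leq\sum_p|f(\lab p)|\,|\xi(p_-)|\,|\eta(p_+)|,
\end{equation}
where $p$ ranges over the reduced paths of length at most $n$.

Each vertex outside $\cC$ has a \emph{parent}, namely its neighbor closest to $\cC$. A reduced path is uniquely a concatenation $\alpha\gamma\beta$, where $\alpha$ takes $i$ steps from child to parent, $\gamma$ takes $m$ steps in $\cC$, and $\beta$ takes $k$ steps from parent to child. It suffices to show that the paths with given $(i,m,k)$ contribute at most $\|f\|_2$ to \eqref{EqPaths}.

We remove $\alpha$ and $\beta$ as in the proof of Haagerup's inequality (\cite{Haa}). Let $\xi_i(y)$ be the norm of the restriction of $\xi$ to the vertices whose $i$-th ancestor is $y$, and define $\eta_k$ in the same way. Both functions have $\ell_2$-norm at most $1$. For a reduced word $v$ of length $m$, let
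\[
\varphi(v)=\Big(\sum_{u,u'}|f(uvu')|^2\Big)^{1/2},
\]
where $|u|=i$, $|u'|=k$, and $uvu'$ is reduced. Then $\|\varphi\|_2\leq\|f\|_2$. For fixed $\gamma$, the pair $(\alpha,\beta)$ is determined by its labels, and also by $(\alpha_-,\beta_+)$. By the Cauchy--Schwarz inequality, the contribution is therefore at most
\begin{equation}\label{EqCore}
\sum_\gamma\varphi(\lab\gamma)\,\xi_i(\gamma_-)\,\eta_k(\gamma_+).
\end{equation}
If $m=0$, then $\gamma$ ranges over the vertices of $X$, and \eqref{EqCore} is at most $\|f\|_2$.

Suppose $m\geq1$, and let $Y$ be the set of vertices $y$ of $\cC$ with $\xi_i(y)\neq0$. For $y\in Y$, let $R_y$ be the set of reduced paths of length $m$ in $\cC$ which start at $y$. Since $i+m\leq n$ and $\xi$ vanishes on $B$, the paths in $R_y$ are injective and have distinct endpoints. Write $y\to y'$ if $y'$ is one of these endpoints, and let
\[
r(y)^2=\sum_{\gamma\in R_y}\varphi(\lab\gamma)^2.
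\]
Two more applications of Cauchy--Schwarz bound \eqref{EqCore} by
\[
\sum_{y\in Y}\xi_i(y)r(y)\Big(\sum_{y':\,y\to y'}\eta_k(y')^2\Big)^{1/2}
\leq\Big(\sum_{y'}\eta_k(y')^2\sum_{y:\,y\to y'}r(y)^2\Big)^{1/2}.
\]
Fix $y'$. The paths in $\bigcup_{y\to y'}R_y$ have pairwise distinct labels. Indeed, two distinct paths with the same label are never at the same vertex at the same time, and they see the same sequence of colors. Their initial vertices would be within distance $2m$ in $\cC$, contrary to the choice of $\kappa$. Therefore $\sum_{y:\,y\to y'}r(y)^2\leq\|\varphi\|_2^2$, and \eqref{EqCore} is again at most $\|f\|_2$.
\end{proof}

Since $\|f\|_2\leq\|f\|_r$, Claim \ref{ClaimRD} and Lemma \ref{LemPower} give condition \eqref{Char3} of Theorem \ref{ThmChar}. So $X$ has ONL for convolution operators.
\end{proof}

\section{Applications I: Doubles of free groups}

We first give a way of checking temperedness at infinity piece by piece. Let $G$ act on a countably infinite set $\Omega$, and let $\partial\Omega$ be the space of nonprincipal ultrafilters on $\Omega$. Fix a unital representation $\theta$ of $\cB(\ell_2(\Omega))$ with kernel $\cK(\ell_2(\Omega))$, and let $u=\theta\circ\pi_\Omega$. The action is tempered at infinity if and only if $u$ is tempered. The restriction of $\theta$ to $\ell_\infty(\Omega)$ is a representation of $C(\partial\Omega)$. Its regular spectral measure $E$ satisfies $u_gE(B)u_g^*=E(gB)$ for all Borel sets $B$.

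\begin{lemma}\label{LemGlue}
Let $P$ be a $G$-set such that $G$ acts freely on $\Omega\times P$. Let $(P_x)_{x\in\Omega}$ be finite subsets of $P$ with $\sup_x|gP_x\triangle P_{gx}|<\infty$ for each $g\in G$, and consider the invariant open set
\[
\partial_0\Omega=\{z\in\partial\Omega\mid\lim_{x\to z}|P_x|<\infty\}.
\]
Suppose there are a countable $G$-set $Q$ and an equivariant Borel map $\phi\colon\partial_0\Omega\to Q$ such that, for each $q\in Q$, the representation of the stabilizer $G_q$ on the range of $E(\phi^{-1}(q))$ is tempered. Then the action of $G$ on $\Omega$ is tempered at infinity.
\end{lemma}

\begin{proof}
The projections $E(\phi^{-1}(q))$ are orthogonal, are permuted by $G$, and sum to $E(\partial_0\Omega)$. So, on the range of $E(\partial_0\Omega)$, the representation $u$ is a direct sum of representations induced from tempered ones. Hence it is tempered there.

On the complement we use the averaging argument familiar from the case of free groups. Let $\zeta_x\in\ell_2(P)$ be the normalized indicator function of $P_x$, or $0$ if $P_x$ is empty. Define a contraction $V\colon\ell_2(\Omega)\to\ell_2(\Omega\times P)$ by $V\delta_x=\delta_x\otimes\zeta_x$. Then
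\[
V^*\pi_{\Omega\times P}(g)V\delta_x=\langle g\zeta_x,\zeta_{gx}\rangle\delta_{gx},
\]
and for fixed $g$ the coefficient tends to $1$ uniformly as $|P_x|\to\infty$. Let $\Omega_n=\{x\mid|P_x|\geq n\}$. As $\pi_{\Omega\times P}$ is tempered, $\lim_n\|\pi_\Omega(f)\chi_{\Omega_n}\|\leq\|f\|_r$ for all $f\in\C G$. Since $1-E(\partial_0\Omega)\leq\theta(\chi_{\Omega_n})$ for all $n$, the representation $u$ is also tempered on the range of $1-E(\partial_0\Omega)$.
\end{proof}

When $X$ is a point, the next lemma is the theorem of Akemann and Ostrand.

\begin{lemma}\label{LemProduct}
Suppose an action of $F$ on a countable set $X$ is tempered at infinity. Then so is the action of $F\times F$ on $X\times F$ given by $(a,b)(x,g)=(ax,agb^{-1})$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{LemGlue} to $\Omega=X\times F$. Let $P=F$, with $(a,b)p=ap$, so the action on $\Omega\times P$ is free. Let $P_{(x,g)}$ be the vertex set of the geodesic $[1,g]$ in the Cayley tree. The geodesics $[a,ag]$ and $[1,agb^{-1}]$ differ in a number of vertices which is bounded in terms of $a$ and $b$.

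An ultrafilter $z$ belongs to $\partial_0\Omega$ if and only if it contains $X\times\{g\}$ for some $g$. Let $\phi(z)=g$. This map is equivariant for the two-sided action on $Q=F$. As this action is transitive, it is enough to consider $q=1$. Its stabilizer is the diagonal copy of $F$, and $E(\phi^{-1}(1))=\theta(\chi_{X\times\{1\}})$. On the range of this projection, $f\in\C F$ acts with norm $\|\pi_X(f)\|_e\leq\|f\|_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDouble}]
Write $\Gamma=F_1*_AF_2$, and for $a\in F$ let $a_i$ be its copy in $F_i$. By Theorem \ref{ThmChar}, we must show that $\Gamma$ has (AO) if and only if the action of $F$ on $X$ is tempered at infinity.

The map $\iota\colon X\to\Gamma$ given by $\iota(aA)=a_1a_2^{-1}$ is well defined and injective, and
\begin{equation}\label{EqIota}
\iota(ax)=a_1\iota(x)a_2^{-1}.
\end{equation}
So $\pi_X$ is contained in the restriction of $\pi_\Gamma$ to a copy of $F$ in $\Gamma\times\Gamma$. This proves the forward implication.

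Conversely, suppose that the action on $X$ is tempered at infinity. Let $T$ be the Bass--Serre tree, whose vertex set is $\Gamma/F_1\sqcup\Gamma/F_2$. The stabilizer $\Gamma_v$ of a vertex $v$ is transitive on the neighbors of $v$. By malnormality, only the identity fixes two adjacent edges. Hence only the identity fixes two distinct edges.

\begin{claim}\label{ClaimVertex}
For all vertices $v$ and $w$, the action of $\Gamma_v\times\Gamma_w$ on $\Gamma$ is tempered at infinity.
\end{claim}

\begin{proof}
The stabilizer of $x\in\Gamma$ is $\{(a,x^{-1}ax)\mid a\in\Gamma_v\cap\Gamma_{xw}\}$. Split $\Gamma$ into three invariant sets, according to whether $d(v,xw)$ is $0$, $1$, or at least $2$. The action on the third set is free.

Each of the first two sets is empty or a single orbit. Given a point $x$ of such an orbit, identify $\Gamma_w$ with $\Gamma_{xw}$ by conjugation. We can then identify $\Gamma_v\times\Gamma_w$ with $F\times F$ so that the stabilizer of $x$ is the diagonal copy of $F$ in the first case, and the diagonal copy of $A$ in the second. These orbits are thus the actions of Lemma \ref{LemProduct} associated with a point and with $X$, respectively.
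\end{proof}

We apply Lemma \ref{LemGlue} to the action of $G=\Gamma\times\Gamma$ on $\Gamma$. Let $P$ be the set of reduced paths of length two in $T$, with $(a,b)p=ap$. The action on $\Gamma\times P$ is free. Fix a vertex $o$, and let $P_x$ consist of the paths in $P$ which are contained in $[o,xo]$. Comparing $[ao,axo]$ with $[o,axb^{-1}o]$ shows that $|aP_x\triangle P_{axb^{-1}}|$ is bounded independently of $x$. The set $\partial_0\Gamma$ consists of those $z$ with $\lim_{x\to z}d(o,xo)<\infty$.

Let $Q$ be the set of ordered pairs of vertices of $T$. By Claim \ref{ClaimVertex}, the restriction of $u$ to the stabilizer of any point of $Q$ is tempered. It therefore remains only to construct an equivariant Borel map $\phi\colon\partial_0\Gamma\to Q$.

Say that $z$ \emph{pins} a pair of edges $(e,e')$ if $xe'=e$ for $z$-almost all $x$. An element of $\Gamma$ is determined by the images of two distinct edges, so a nonprincipal $z$ pins at most one pair. If $z$ pins $(e,e')$, then $(a,b)z$ pins $(ae,be')$. In this case, let $\phi(z)$ be the pair formed by the endpoints of $e$ and $e'$ which lie in $\Gamma/F_1$.

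Suppose that $z\in\partial_0\Gamma$ pins no pair. An edge $e$ cuts $T$ into two halves. Given a vertex $w$, one of these halves contains $xw$ for $z$-almost all $x$. This half does not depend on $w$: if $w$ and $w'$ span an edge $e'$, then $e$ separates $xw$ from $xw'$ only when $xe'=e$. Orient $e$ towards this half.

No vertex has two outgoing edges, since these would point to disjoint halves. It follows that there is at most one sink. If one can follow outgoing edges from $o$ for $t$ steps, then $d(o,xo)\geq t$ for $z$-almost all $x$. As $z\in\partial_0\Gamma$, this process stops, so there is exactly one sink $\sigma(z)$. Since the orientation does not depend on $w$, we have $\sigma((a,b)z)=a\sigma(z)$.

The image $z^{-1}$ of $z$ under inversion also belongs to $\partial_0\Gamma$ and pins no pair. Let
\[
\phi(z)=(\sigma(z),\sigma(z^{-1})).
\]
As $((a,b)z)^{-1}=(b,a)z^{-1}$, the map $\phi$ is equivariant. Its fibers are obtained from clopen sets by countable unions and intersections, so it is Borel.
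\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Let $F$, $A$, and the cubic graphs $Z_j\subseteq X$ be given by Theorem \ref{ThmExample}. The group $\Gamma=F_1*_AF_2$ is finitely generated and torsion-free, and it has (AO) by Theorem \ref{ThmDouble}. Let $h\colon\Gamma\to F$ be the homomorphism with $h(a_1)=h(a_2)=a$. Its kernel acts freely on $T$, and so it is free. Free groups are exact and exactness is preserved by extensions (\cite{KW}), so $\Gamma$ is exact.

Suppose that $\mu$ satisfies \eqref{EqBiexact}. For $x\in X$, let $\nu_x\in\Prob(F)$ be the image of $\mu(\iota(x))$ under $h$. By \eqref{EqIota},
\begin{equation}\label{EqNu}
\lim_{x\to\infty}\max_{s\in S}\|\nu_{s^{-1}x}-s^{-1}\nu_x\|_1=0.
\end{equation}
Fix $j$ and let $V_j$ be the vertex set of $Z_j$. Define a cubic graph on $V_j\times F$ by joining $(x,g)$ to $(s^{-1}x,s^{-1}g)$ whenever the edge labelled $s$ from $x$ to $s^{-1}x$ lies in $Z_j$. Reduced paths in this graph read reduced words, so it is a forest.

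In a cubic forest, at least $|B|$ edges leave each finite set of vertices $B$. Apply this to the superlevel sets of the summable function $(x,g)\mapsto\nu_x(g)$ and integrate. We obtain
\[
\sum\|\nu_{s^{-1}x}-s^{-1}\nu_x\|_1\geq\sum_{x\in V_j}\sum_{g\in F}\nu_x(g)=|V_j|,
\]
where the first sum is over the $3|V_j|/2$ edges of $Z_j$. So, for every $j$, some term is at least $2/3$. This contradicts \eqref{EqNu}, and hence $\Gamma$ is not bi-exact.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorMain}]
The absence of a lift follows from \cite[Lemma 15.1.4]{BO}, quoted in the introduction. An element $x$ with finite conjugacy class commutes with a finite index subgroup of $F_1$. As $A$ has infinite index, this subgroup fixes exactly one vertex of $T$. So $x\in F_1$, and hence $x=1$ because $F_1$ is free and nonabelian. Thus $L(\Gamma)$ is a $\mathrm{II}_1$ factor. The von Neumann algebra of an exact group with (AO) is solid (\cite{OzSolid}), and a group von Neumann algebra is biexact if and only if the group is bi-exact (\cite{DP}).
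\end{proof}

\section{Applications II: Non-exact groups}

Let $\lambda=1/100$ and fix a $\lambda$-small labelling of $Z=\bigsqcup_jZ_j$ by $S$. The group it defines is
\[
\Gamma=\langle S\mid\text{labels of closed paths in }Z\rangle.
\]
Let $Y$ be its Cayley graph. A \emph{relator} is the image of a label-preserving map from some $Z_j$ to $Y$. We use the following standard facts, which can all be found in \cite[\S2]{GS}. The third is a consequence of Strebel's curvature formula (\cite{Str}).
\begin{enumerate}
\item[(a)] Each label-preserving map $Z_j\to Y$ is an isometric embedding with convex image.
\item[(b)] Each closed path in $Y$ bounds a van Kampen diagram in which every face reads the label of a simple closed path in $Z$, and the label of every interior arc occurs on two distinct paths in $Z$.
\item[(c)] If such a diagram is a disc with at least two faces, then
\[
\sum_\Pi\big(6-2e(\Pi)-i(\Pi)\big)\geq6,
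\]
where $e(\Pi)$ and $i(\Pi)$ are the numbers of exterior and interior maximal arcs of the face $\Pi$.
\end{enumerate}
By smallness, each interior arc of a face $\Pi$ has length less than $\lambda|\partial\Pi|$. For the same reason, a reduced path lying in two distinct relators $W$ and $W'$ has length less than $\lambda\girth(W)$. By (a), the intersection of a geodesic with a relator is connected.

\begin{lemma}\label{LemQuad}
Let $\alpha_1,\dots,\alpha_4$ be the sides of a geodesic quadrangle in $Y$, some of which may be trivial. Let $z$ be a vertex of $\alpha_1$ which lies on no other side. Then $z$ lies on a simple closed path $C$ in a relator such that the numbers $\ell_k$ of edges of $\alpha_k$ on $C$ satisfy
\[
\ell_k\leq|C|/2\quad\text{and}\quad\ell_1+\ell_2+\ell_3+\ell_4\geq(1-12\lambda)|C|.
\]
\end{lemma}

\begin{proof}
The first inequality holds for every closed path $C$, since $\alpha_k$ is a geodesic and $C$ has diameter at most $|C|/2$.

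Fill the quadrangle with a diagram as in (b). The boundary path visits $z$ only once and does not backtrack there. So $z$ lies on a face $\Pi_0$ of a disc component $D$ of the diagram. Let $C$ be the image of $\partial\Pi_0$ in $Y$. By (a), it is a simple closed path in a relator. It suffices to show that $i(\Pi_0)\leq12$, and we may assume that $D$ has at least two faces.

Each excursion of the boundary path away from $D$ is closed, and so it passes through a corner of the quadrangle. Hence $\partial D$ is a concatenation of at most four geodesics.

Consider the terms of the sum in (c) for $D$. If $e(\Pi)\geq2$, then $i(\Pi)\geq2$ and the term is at most $0$. Suppose that $e(\Pi)=0$, or that $e(\Pi)=1$ and the exterior arc lies in one of the four geodesics. Then interior arcs cover at least half of $\partial\Pi$, so $i(\Pi)\geq50$ and the term is negative. At most four faces remain, and each contributes at most $3$. By (c), every term is therefore at least $-6$. This gives $i(\Pi_0)\leq12$.
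\end{proof}

\begin{lemma}\label{LemEntry}
If a geodesic starting at $y$ first meets a relator $W$ at $v$, then $d(y,v)\leq3d(y,W)+1$.
\end{lemma}

\begin{proof}
Assume $v\neq y$. Let $z$ be the vertex preceding $v$, and let $w\in W$ be closest to $y$. Consider the triangle formed by the given geodesic $\alpha_1=[y,v]$ and by geodesics $\alpha_2=[v,w]\subseteq W$ and $\alpha_3=[w,y]$. If $z\in\alpha_3$, we are done.

Otherwise, let $C$ be given by Lemma \ref{LemQuad}. As $z\notin W$, the path $C$ lies in a relator other than $W$, and so $\ell_2\leq\lambda|C|$. Hence $\ell_3\geq(1/2-13\lambda)|C|\geq|C|/4$. So $C$ meets $\alpha_3$ and $|C|\leq4d(y,W)$. Therefore $d(y,z)\leq d(y,W)+|C|/2\leq3d(y,W)$.
\end{proof}

Call a relator $W$ \emph{long} for a geodesic $\gamma$ if $\gamma\cap W$ has length at least $\girth(W)/4$. A vertex of $\gamma$ lies in at most two long relators. Indeed, among three intervals with a common point, one is covered by the other two, while $2\lambda<1/4$.

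For each $x\in\Gamma$, fix a geodesic $\gamma_x$ from $1$ to $x$. Given $n\geq1$, we define two finite sets whose elements are vertices and relators.
\begin{itemize}
\item For $|x|\geq20n$, the set $\Sigma_0(x)$ consists of the vertex $\gamma_x(10n)$ and the relators long for $\gamma_x$ which contain it.
\item For all $x$, the set $\Sigma(x)$ consists of the vertices of $\gamma_x$ within distance $40n$ of $1$ and the relators long for $\gamma_x$ which contain one of them.
\end{itemize}
Then $|\Sigma_0(x)|\leq3$ and $|\Sigma(x)|\leq123n$.

\begin{lemma}\label{LemPivot}
If $|a|,|b|\leq n$ and $|x|\geq20n$, then $a\Sigma_0(x)\cap\Sigma(axb^{-1})\neq\emptyset$.
\end{lemma}

\begin{proof}
Let $x'=axb^{-1}$. Form a quadrangle with opposite sides $\alpha_1=a\gamma_x$ and $\alpha_3=\gamma_{x'}$, and with $\alpha_2$ and $\alpha_4$ of length at most $n$. The vertex $z=a\gamma_x(10n)$ satisfies $d(1,z)\leq11n$ and $d(z,\alpha_2\cup\alpha_4)\geq9n$. If $z\in\alpha_3$, then $z$ belongs to both sets.

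Otherwise, let $C$ be given by Lemma \ref{LemQuad}, and let $W$ be the relator containing it. If $C$ meets $\alpha_2\cup\alpha_4$, then $|C|\geq18n$. So $\ell_2+\ell_4\leq|C|/9$ in any case, and
\[
\min(\ell_1,\ell_3)\geq(1/2-12\lambda-1/9)|C|\geq|C|/4.
\]
Thus $W$ is long for both $a\gamma_x$ and $\gamma_{x'}$. As $z\in W$, we have $W\in a\Sigma_0(x)$. By Lemma \ref{LemEntry}, $\gamma_{x'}$ enters $W$ within distance $33n+1$ of $1$. Hence $W\in\Sigma(x')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSC}]
We turn Lemma \ref{LemPivot} into a factorization by inclusion--exclusion. Ozawa used this device to prove that hyperbolic groups are weakly amenable (\cite{OzWA}).

Let $P$ be the collection of nonempty sets $\tau$ of vertices and relators with $|\tau|\leq3$. Let $\Gamma\times\Gamma$ act on $\Gamma\times P$ by $(a,b)(x,\tau)=(axb^{-1},a\tau)$. Relators are finite, so this action has finite stabilizers and $\pi_{\Gamma\times P}$ is tempered.

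Fix $n\geq1$ and define $V_0,V\colon\ell_2(\Gamma)\to\ell_2(\Gamma\times P)$ by
\[
V_0\delta_x=\sum_{\tau\in P,\ \tau\subseteq\Sigma_0(x)}(-1)^{|\tau|+1}\delta_{(x,\tau)}
\quad\text{and}\quad
V\delta_x=\sum_{\tau\in P,\ \tau\subseteq\Sigma(x)}\delta_{(x,\tau)},
\]
with $V_0\delta_x=0$ if $|x|<20n$. Each of these operators sends distinct basis vectors to orthogonal vectors. So $\|V_0\|\leq\sqrt7$ and $\|V\|\leq(123n)^{3/2}$.

Let $|a|,|b|\leq n$, $|x|\geq20n$, and $x'=axb^{-1}$. By Lemma \ref{LemPivot},
\[
V^*\pi_{\Gamma\times P}(a,b)V_0\delta_x=\sum_{\emptyset\neq\tau\subseteq a\Sigma_0(x)\cap\Sigma(x')}(-1)^{|\tau|+1}\delta_{x'}=\delta_{x'}.
\]
Hence, if $f\in\C[\Gamma\times\Gamma]$ is supported on such pairs $(a,b)$, then $\pi_\Gamma(f)-V^*\pi_{\Gamma\times P}(f)V_0$ has finite rank. Therefore
\[
\|\pi_\Gamma(f)\|_e\leq\sqrt7\,(123n)^{3/2}\|f\|_r,
\]
and $\Gamma$ has (AO) by Lemma \ref{LemPower}.

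For the last assertion, apply Theorem \ref{ThmOsajda} to cubic graphs with $\lambda=1/100$. By (a), these graphs embed isometrically in $Y$. So $\Gamma$ does not have property A (\cite{Wil}), and hence it is not exact (\cite{OzExact}).
\end{proof}

\section{Are there finitely presented examples?}

Both counterexamples use infinitely many relations. The subgroup $A$ of Theorem \ref{ThmExample} is not finitely generated, and the non-exact groups of Theorem \ref{ThmSC} require infinitely many graphs $Z_j$. In another direction, bi-exactness is invariant under measure equivalence (\cite{SakoME}) and under isomorphism of group von Neumann algebras (\cite{DP}). By Theorem \ref{ThmMain}, these results do not decide the corresponding questions for (AO).

\begin{question}
\leavevmode
\begin{enumerate}
\item Is every finitely presented group with (AO) bi-exact?
\item Is (AO) invariant under measure equivalence, or under isomorphism of group von Neumann algebras?
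\end{enumerate}
\end{question}

\end{document}
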